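\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newtheoremstyle{repeated}{\topsep}{\topsep}{\itshape}{}{\bfseries}{.}{ }{\thmname{#1}\thmnote{ #3}}
\theoremstyle{repeated}
\newtheorem*{reptheorem}{Theorem}

\DeclareMathOperator{\dom}{dom}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\rest}{{\restriction}}

\begin{document}

\title[Injective Banach spaces and their squares]
{An injective Banach space need not be isomorphic to its square}
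\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46B03, 46B26, 46M10, 47L10, 06E15, 54G05}

\begin{abstract}
We construct in ZFC an infinite dimensional $1$-injective Banach space $X$ which is not
isomorphic to $X\oplus X$. In fact $X^{n+1}$ embeds into $X^n$ for no $n$, and $X$ has no
complex structure. Such spaces exist in every density that an infinite dimensional
$1$-injective space can have, starting with the continuum. The usual way of limiting the
operators on a space $C(K)$, by leaving out suprema, is not available here, because the
lattice $C(K)$ has to be Dedekind complete.

The basic examples are spaces $C(K)$, with $K$ extremally disconnected, on which every
operator is the sum of a multiplication by a continuous function and an operator which has
arbitrarily small norm on some nonzero band inside every nonzero band. They are obtained by
adapting the ladders of free coordinates with which Koszmider, Shelah and \'Swi\k{e}tek built
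large indecomposable spaces.
\end{abstract}

\maketitle

\section{Introduction}

The isomorphic study of injective Banach spaces has left open the following questions, which
go back to the work of Rosenthal (\cite{rosenthal-acta}; see \cite{accgm} for an account of
the subject):
\vskip 6pt
\begin{enumerate}
\item[(A)] {\it Is every infinite dimensional injective Banach space $X$ isomorphic to
$X\oplus X$?}
\vskip 6pt
\item[(B)] {\it Is every such $X$ isomorphic to the $\ell_\infty$-sum $\ell_\infty(X)$ of
countably many copies of itself?}
\end{enumerate}
\vskip 6pt
A Banach space $X$ is injective if every operator into $X$ from a subspace of a Banach space
extends to the whole space. It is $1$-injective if this can be done without increasing the
norm. By the theorem of Goodner, Nachbin and Kelley (\cite{kelley}), the $1$-injective spaces
are, up to isometry, the spaces $C(K)$ with $K$ Stonean, that is, compact Hausdorff and
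extremally disconnected. A positive answer to (B) would give one to (A). By Pe\l czy\'nski's
decomposition method, either would reduce the classification of injective spaces to deciding
which of them embed into which.

Both questions have a positive answer for $\ell_\infty(\Gamma)$ and for $L_\infty$ of a finite
measure. Hence the same is true for injective subspaces of $\ell_\infty$ (\cite{lindenstrauss})
and for injective biduals (\cite{haydon}). As far as we know, no counterexample has been
found, $1$-injective or not. On the other hand, many Banach spaces are known not to be
isomorphic to their squares. The first were the James space (\cite{bp}) and $C([0,\omega_1])$
(\cite{semadeni}). Later came a reflexive example (\cite{figiel}), hereditarily indecomposable
spaces (\cite{gm}), spaces $C(K)$ with few operators (\cite{few}, \cite{kss}), and recently a
space of continuous functions on a separable compact line (\cite{kucharski}).

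None of these spaces contains $\ell_\infty$, while every infinite dimensional injective space
does (\cite{rosenthal-studia}). In particular, on an infinite dimensional injective $C(K)$ there
are always operators which are not weakly compact perturbations of multiplications. So we need
a larger class of negligible operators. For a clopen $V\subseteq K$ we identify $C(V)$ with the
band of all functions in $C(K)$ which vanish outside $V$.

\begin{definition}\label{def-thin}
Let $K$ be a Stonean space and $Y$ a Banach space.
\begin{enumerate}
\item An operator $S\colon C(K)\to Y$ is called thin if for every nonempty open $U\subseteq K$
and every $\varepsilon>0$ there is a nonempty clopen $V\subseteq U$ with
$\|S\rest C(V)\|\leq\varepsilon$.
\item An operator $T$ on $C(K)$ is called a thin perturbation of a multiplication if
$T=M_g+S$, where $g\in C(K)$, $M_gf=gf$, and $S$ is thin.
\end{enumerate}
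\end{definition}

We answer (A) and (B) in the negative by proving the next two theorems. Neither needs any
set-theoretic hypothesis.

\begin{theorem}\label{main1}
Let $\kappa$ be an infinite cardinal with $\kappa^\omega=\kappa$. There is a $1$-injective
Banach space $X$ of density $\kappa$ such that
\begin{enumerate}
\item $X^m$ embeds isomorphically into $X^n$ only if $m\leq n$,
\item $X$ is not isomorphic to the square of any Banach space, and it has no complex structure.
\end{enumerate}
In particular $X$ is isomorphic neither to $X\oplus X$ nor to $\ell_\infty(X)$.
\end{theorem}
\begin{proof}
Apply Proposition \ref{all-densities} to the space given by Theorem \ref{small}.
\end{proof}

The restriction on $\kappa$ is necessary. The density of an infinite dimensional $1$-injective
space is the cardinality of an infinite complete Boolean algebra, and by a theorem of Pierce
such a cardinal satisfies $\kappa^\omega=\kappa$ (\cite[\S12]{koppelberg}).

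\begin{theorem}\label{main2}
Let $\lambda=\cc$, or let $\lambda=\mu^+$ for an infinite cardinal $\mu$ with $\mu^\cc=\mu$.
There is a Stonean space $K$ such that $C(K)$ has density $\lambda$ and
\begin{enumerate}
\item every operator on $C(K)$ is a thin perturbation of a multiplication,
\item for clopen $U,V\subseteq K$, the space $C(U)$ embeds isomorphically into $C(V)$ only if
$U\subseteq V$,
\item no nonzero band $C(U)$ is isomorphic to its square.
\end{enumerate}
For $\lambda=\cc$ the space $K$ can be taken c.c.c. For $\lambda=\mu^+$ there are $2^\lambda$
such spaces $C(K)$ with no one-to-one operator from any of them into another.
\end{theorem}
\begin{proof}
Combine Theorems \ref{large} and \ref{small} with Theorem \ref{criterion} and Corollary
\ref{bands}.
\end{proof}

The number of isomorphism types of general spaces $C(K)$ of a given density is discussed in
\cite{kkm}.

Our starting point is the method of Koszmider, Shelah and \'Swi\k{e}tek \cite{kss}, which
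builds on Shelah's endo-rigid Boolean algebras. They begin with a large family of independent
coordinates. To defeat an operator they choose a ladder of coordinates converging to an ordinal
$\alpha$ of countable cofinality, select at each rung a piece according to the behaviour of the
operator, and adjoin one element determined by the whole ladder. Ladders converging to other
ordinals meet only a bounded part of $\alpha$, so they cannot repair the operator. The
contradiction in \cite{kss} comes from a supremum which exists while another one is missing.

In a Stonean space no supremum is missing, and every operator from a subspace of $C(K)$ into
$C(K)$ extends. So we use a ladder for a different purpose. We decide whether the infimum of its
rungs is zero, and we try to make the operator vanish on this infimum. Ladders converging to
$\alpha$ are allowed to have a nonzero infimum only inside one clopen set, which is assigned to
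$\alpha$ in advance. Inside that set all of them are allowed, so the prediction principle
$\diamondsuit$ of \cite{kss} is not needed. The resulting asymmetry is expressed by the
following notion.

\begin{definition}\label{def-confining}
An infinite Stonean space $K$ is called confining if the following holds.
\par\noindent\underline{For all}
\begin{enumerate}[(i)]
\item positive operators $R\colon C(K)\to C(K)$ and
\item nonempty clopen sets $U\subseteq K$
\end{enumerate}
\noindent\underline{there is} a nonempty clopen $V\subseteq U$ such that $R1_V$ vanishes
outside $U$.
\end{definition}

In Section 2 we derive the consequences of this property. The main one is:
\vskip 6pt
\begin{reptheorem}[\ref{criterion}]
If $K$ is confining, then every operator $T$ on $C(K)$ can be written in a unique way as
$M_g+S$ with $g\in C(K)$ and $S$ thin. The map $\Phi(T)=g$ is a unital algebra homomorphism of
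norm one from $\LL(C(K))$ onto $C(K)$.
\end{reptheorem}
\vskip 6pt
Section 3 describes the passage from a family of sets to a Stonean space. Section 4 carries out
the plan above with ladders of ordinals and gives large confining spaces. In Section 5 we replace
the ordinal $\alpha$ by a member of an almost disjoint family of subsets of $\N$, and the
pigeonhole principle for infinite cardinals by a finite one. This gives:
\vskip 6pt
\begin{reptheorem}[\ref{small}]
There is a confining c.c.c. space $K$ such that $C(K)$ has density $\cc$.
\end{reptheorem}
\vskip 6pt
Three further ideas are borrowed. Placing different, mutually unembeddable structures below
different elements is the standard route to rigid complete Boolean algebras, see Shelah
\cite{shelah}. Rigidity of the algebra does not by itself settle (A), since an isomorphism of
Banach spaces need not come from a map of the Stone spaces. The function $g$ in Lemma
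\ref{diagonal} is the usual central part of a positive operator (see \cite{voigt}). The finite
sets in Section 5 are slaloms, as in localization forcing (\cite{bj}), and separating their
scales along almost disjoint sets is in the spirit of Goldstern and Shelah \cite{gs}.

Part (1) of Theorem \ref{main1} also holds for complex scalars. If $X$ is the real space $C(M)$
with $M$ Stonean, then the space of continuous complex functions on $M$ is $1$-injective as a
complex space, and as a real space it is isomorphic to $X^2$. We do not know whether two
injective spaces which embed into each other must be isomorphic.

For set theory we refer to \cite{jech} and \cite{kunen}, for Boolean algebras to
\cite{koppelberg}, and for positive operators to \cite{ab}. We use these conventions:
\begin{itemize}
\item scalars are real, operators are bounded and linear, and $\LL(X)$ is the algebra of all
operators on $X$,
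\item finite direct sums carry the maximum norm,
\item $\N=\{1,2,\dots\}$, $\cc=2^\omega$, and $1_V$ is the characteristic function of $V$,
\item $E^\lambda_\omega$ is the set of ordinals below $\lambda$ of cofinality $\omega$.
\end{itemize}

\section{Few operators from confinement}

In this section we prove Theorem \ref{criterion} and deduce the statements about powers. We
use the fact that for a Stonean $K$ every nonempty subset of $C(K)$ which is bounded below has
an infimum in $C(K)$.

\begin{lemma}\label{regular}
Let $K$ and $L$ be Stonean. Every operator $T\colon C(K)\to C(L)$ is a difference $R_1-R_2$ of
positive operators. If $V\subseteq K$ is clopen and $(R_1+R_2)1_V=0$, then $T$ vanishes on
$C(V)$.
\end{lemma}
\begin{proof}
In both spaces the norm bounded sets are the order bounded ones, so $T$ is order bounded. As
$C(L)$ is Dedekind complete, the Riesz--Kantorovich theorem (\cite[Chapter 1]{ab}) gives $R_1$
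and $R_2$. For $f\in C(V)$ we have $|Tf|\leq\|f\|(R_1+R_2)1_V$.
\end{proof}

\begin{lemma}\label{thin}
Let $K$ be Stonean.
\begin{enumerate}
\item The thin operators from $C(K)$ into $Y$ form a linear space.
\item If $S\colon C(K)\to Y$ is thin, $A\colon Y\to Z$ is an operator and $h\in C(K)$, then $AS$
and $SM_h$ are thin.
\item If $S\colon C(K)\to C(K)$ is thin and $g\in C(K)$, then $\|g\|\leq\|M_g+S\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a sum of two thin operators, choose a clopen set for the first one and then a smaller
clopen set for the second one. This gives (1). Part (2) holds because $M_h$ maps each $C(V)$
into itself. For (3), suppose that $|g|>t$ on a nonempty open set $U$ and let $\varepsilon>0$.
Choose a nonempty clopen $V\subseteq U$ with $\|S1_V\|\leq\varepsilon$. Then
$\|(M_g+S)1_V\|\geq t-\varepsilon$.
\end{proof}

\begin{lemma}\label{diagonal}
Let $K$ be Stonean and let $R$ be a positive operator on $C(K)$. There is $g\in C(K)$ such that
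$S=R-M_g$ is positive and has the following property: for every nonempty clopen $U\subseteq K$
and every $\varepsilon>0$ there is a nonempty clopen $W\subseteq U$ such that
$S1_W<\varepsilon$ on $W$.
\end{lemma}
\begin{proof}
For a finite partition $\pi$ of $K$ into clopen sets put
\[g_\pi=\sum_{E\in\pi}1_E\cdot R1_E\geq0,\]
and let $g$ be the infimum of all the functions $g_\pi$ in $C(K)$. Using the partition
$\{V,K\setminus V\}$ we see that $g1_V\leq R1_V$ for every clopen $V$, that is, $S1_V\geq0$.
Nonnegative combinations of such functions $1_V$ are dense in the positive cone, so $S$ is
positive.

Given $U$ and $\varepsilon$, the function $g+\varepsilon1_U$ is not a lower bound of the
functions $g_\pi$. So there are $\pi$ and $x\in K$ with
$g_\pi(x)<g(x)+\varepsilon1_U(x)$. Since $g\leq g_\pi$, we have $x\in U$. Let $E\in\pi$ contain
$x$ and let $W\subseteq U\cap E$ be a clopen neighbourhood of $x$ on which
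$g_\pi<g+\varepsilon$. On $W$ we have
\[S1_W=R1_W-g\leq R1_E-g=g_\pi-g<\varepsilon.\qedhere\]
\end{proof}

\begin{theorem}\label{criterion}
If $K$ is confining, then every operator $T$ on $C(K)$ can be written in a unique way as
$M_g+S$ with $g\in C(K)$ and $S$ thin. The map $\Phi(T)=g$ is a unital algebra homomorphism of
norm one from $\LL(C(K))$ onto $C(K)$.
\end{theorem}
\begin{proof}
By Lemmas \ref{regular} and \ref{thin} (1), it is enough to find the decomposition when $T$ is
positive. Let $g$ and $S=T-M_g$ be given by Lemma \ref{diagonal}. Fix a nonempty clopen $U$ and
$\varepsilon>0$, and let $W\subseteq U$ be as in that lemma. Apply Definition
\ref{def-confining} to $S$ and $W$. We obtain a nonempty clopen $V\subseteq W$ such that $S1_V$
vanishes outside $W$. On $W$ we have $0\leq S1_V\leq S1_W<\varepsilon$. Hence for $f\in C(V)$
\[|Sf|\leq\|f\|\,S1_V\leq\varepsilon\|f\|.\]
So $S$ is thin.

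By Lemma \ref{thin} (1) and (3), the decomposition is unique and $\Phi$ is linear of norm one.
Clearly $\Phi(M_g)=g$. Finally, if $S$ and $S'$ are thin, then
\[(M_g+S)(M_h+S')=M_{gh}+SM_h+(M_g+S)S',\]
and the last two terms are thin by Lemma \ref{thin} (2).
\end{proof}

\begin{corollary}\label{bands}
Let $K$ be confining and let $U_1,\dots,U_m,V_1,\dots,V_n$ be clopen subsets of $K$. The space
$X=\bigoplus_{i\leq m}C(U_i)$ embeds isomorphically into $Y=\bigoplus_{j\leq n}C(V_j)$ if and
only if
\[\sum_{i\leq m}1_{U_i}\leq\sum_{j\leq n}1_{V_j}.\]
\end{corollary}
\begin{proof}
If the inequality holds, we get an isometric embedding by splitting both spaces along the atoms
of the finite algebra generated by the sets $U_i$ and $V_j$.

Conversely, let $J\colon X\to Y$ be an isomorphic embedding. As $X$ is injective, there is
$Q\colon Y\to X$ such that $QJ$ is the identity. Let $D_X$ and $D_Y$ be the diagonal projections
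of $C(K)^m$ onto $X$ and of $C(K)^n$ onto $Y$. Then
\[D_X=(QD_Y)\,D_Y\,(JD_X).\]
Regard the four operators in this identity as matrices over $\LL(C(K))$, apply $\Phi$ to all
entries, and evaluate at a point $x\in K$. We obtain an identity of real matrices. The left side
has rank $\sum_i1_{U_i}(x)$, and the middle factor on the right has rank $\sum_j1_{V_j}(x)$.
\end{proof}

To change the density we add a summand which cannot interfere with $C(K)$.

\begin{lemma}\label{measure}
Let $K$ be confining and let $L$ be a Stonean space carrying a strictly positive Radon
probability measure $\nu$. Then every operator $T\colon C(K)\to C(L)$ is thin.
\end{lemma}
\begin{proof}
Write $T=R_1-R_2$ as in Lemma \ref{regular} and define a positive operator on $C(K)$ by
\[Rf=\Big(\int(R_1+R_2)f\,d\nu\Big)1_K.\]
Every nonempty open subset of $K$ contains a nonempty clopen $U\neq K$. Choose a nonempty clopen
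$V\subseteq U$ such that $R1_V$ vanishes outside $U$. The function $R1_V$ is constant, so it is
zero. As $\nu$ is strictly positive, $(R_1+R_2)1_V=0$. Hence $T$ vanishes on $C(V)$.
\end{proof}

\begin{proposition}\label{all-densities}
Suppose that $K$ is confining and that $C(K)$ has density $\cc$. Let $\kappa=\kappa^\omega$ be an
infinite cardinal and let $L$ be the Stone space of the measure algebra of $\{0,1\}^\kappa$.
Then $X=C(K)\oplus C(L)$ has all the properties listed in Theorem \ref{main1}.
\end{proposition}
\begin{proof}
The measure algebra is complete and has cardinality $\kappa^\omega=\kappa\geq\cc$. So $X$ is
$1$-injective and has density $\kappa$.

Write operators on $X$ as $2\times2$ matrices, fix $x\in K$, and put $\chi(T)=\Phi(T_{11})(x)$.
We have
\[(TT')_{11}=T_{11}T'_{11}+T_{12}T'_{21},\]
and the last term is thin by Lemmas \ref{measure} and \ref{thin} (2). So
$\chi\colon\LL(X)\to\R$ is a unital homomorphism.

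An isomorphic embedding of $X^m$ into $X^n$ has a left inverse, because $X^m$ is injective.
Applying $\chi$ to all entries we get a left invertible real $n\times m$ matrix, so $m\leq n$.
A complex structure on $X$ is an operator $J$ with $J^2=-\mathrm{Id}$, and it would give
$\chi(J)^2=-1$. Every square $Y\oplus Y$ has such an operator, namely $J(y,z)=(-z,y)$. Finally,
$\ell_\infty(X)$ is isomorphic to its own square.
\end{proof}

\section{Controlling intersections and the density}

Both constructions produce a family of sets, which is then turned into a Stonean space in a
standard way.

\begin{definition}\label{def-system}
A system on a nonempty set $\Omega$ is a family $P$ of nonempty subsets of $\Omega$ such that
$\Omega\in P$, and $p\cap q\in P$ whenever $p,q\in P$ and $p\cap q\neq\emptyset$. We give
$\Omega$ the topology with base $P$ and denote by $K_P$ the Stone space of the algebra of its
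regular open sets. For $p\in P$ we denote by $[p]$ the clopen subset of $K_P$ which corresponds
to the interior of the closure of $p$.
\end{definition}

The regular open algebra is complete, so $K_P$ is Stonean.

\begin{lemma}\label{system}
Let $P$ be a system.
\begin{enumerate}
\item Each $[p]$ is nonempty, and every nonempty open subset of $K_P$ contains some $[p]$.
\item $[p_1]\cap\dots\cap[p_n]$ is equal to $[p_1\cap\dots\cap p_n]$ if
$p_1\cap\dots\cap p_n\neq\emptyset$, and is empty otherwise. In particular $q\subseteq p$ implies
$[q]\subseteq[p]$.
\item If $K_P$ is infinite, then the density of $C(K_P)$ is the number of clopen subsets of
$K_P$. If moreover $\theta$ is an infinite cardinal and every pairwise disjoint subfamily of $P$
has at most $\theta$ elements, then this number is at most $|P|^\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $P$ is a base consisting of nonempty sets. Part (2) holds because, on
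open sets, the operation of taking the interior of the closure preserves finite intersections.
In (3), characteristic functions of distinct clopen sets are at distance one, and their
rational combinations are dense in $C(K_P)$. A regular open set is the interior of the closure
of the union of any maximal disjoint family of members of $P$ contained in it. This gives the
bound.
\end{proof}

\begin{lemma}\label{test}
Let $P$ be a system such that $K_P$ is infinite. Suppose that for every positive operator $R$ on
$C(K_P)$ with $\|R\|\leq1$ and every $a\in P$ there is $b\in P$ such that $b\subseteq a$ and
\[\inf_{x\in[p]}(R1_{[b]})(x)=0\quad\text{for every $p\in P$ disjoint from $a$.}\]
Then $K_P$ is confining.
\end{lemma}
\begin{proof}
Let $R$ and $U$ be as in Definition \ref{def-confining}. We may assume that $\|R\|\leq1$. Choose
$a\in P$ with $[a]\subseteq U$, let $b$ be as in the hypothesis, and put $V=[b]$. Suppose that
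$R1_V$ does not vanish outside $[a]$. Then for some $\varepsilon>0$ the open set
$\{x\notin[a]:(R1_V)(x)>\varepsilon\}$ is nonempty, so it contains some $[p]$. By Lemma
\ref{system} (2), $p$ is disjoint from $a$, which contradicts the choice of $b$.
\end{proof}

\section{Ladders of ordinals}

In this section $\mu$ is an infinite cardinal with $\mu^\cc=\mu$, and $\lambda=\mu^+$. By
Hausdorff's formula, $\lambda^\omega=\lambda^\cc=\lambda$.

We say that a partial function $p$ from $\lambda$ into $\N$ accumulates at an ordinal $\alpha>0$
if $\sup(\dom p\cap\alpha)=\alpha$. Let $Q$ be the set of all partial functions from $\lambda$
into $\N$ which accumulate at only finitely many ordinals. The domain of a member of $Q$ has
order type less than $\omega^2$. So it is countable and bounded in $\lambda$, and $|Q|=\lambda$.
Two partial functions are compatible if their union is a function.

The stationary set $E^\lambda_\omega$ can be split into $\lambda$ stationary sets
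(\cite[Theorem 8.10]{jech}). So we can fix pairwise disjoint stationary sets
\[S_{i,a}\subseteq E^\lambda_\omega\qquad(i<\lambda,\ a\in Q)\]
such that every member of $S_{i,a}$ is greater than $\sup\dom a$. The index $i$ serves only to
produce many spaces at once.

\begin{definition}\label{def-PI}
For a nonempty $I\subseteq\lambda$, let $P_I$ be the set of all $p\in Q$ with the following
property: if $p$ accumulates at $\alpha$, then $\alpha\in S_{i,a}$ for some $i\in I$ and some
$a\in Q$ such that $p$ extends $a$.
\end{definition}

\begin{lemma}\label{PI}
Let $I\subseteq\lambda$ be nonempty.
\begin{enumerate}
\item Every finite partial function from $\lambda$ into $\N$ belongs to $P_I$.
\item If $p,q\in P_I$ are compatible, then $p\cup q\in P_I$.
\item If $p\in P_I$ and $\beta<\lambda$, then $p\rest\beta\in P_I$.
\item Every family of pairwise incompatible members of $P_I$ has at most $\cc$ elements.
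\end{enumerate}
\end{lemma}
\begin{proof}
A finite function accumulates nowhere, and $p\cup q$ accumulates only where $p$ or $q$ does. This
gives (1) and (2). If $p\rest\beta$ accumulates at $\alpha$, then $\alpha\leq\beta$ and $p$
accumulates at $\alpha$. The corresponding $a$ has its domain in $\alpha$, so $p\rest\beta$
extends it. This gives (3). Part (4) is true for the set of all countable partial functions
into $\N$ (\cite[Lemma VII.6.10]{kunen}).
\end{proof}

To each $p\in P_I$ we associate the set of its extensions in $\N^\lambda$. By Lemma \ref{PI} these
sets form a system. Two of them meet exactly when the functions are compatible, and extending
a function shrinks its set. We write $K_I$ for the resulting Stonean space and $[p]_I$ for the
clopen set given by $p$.

The next lemma produces one rung of a ladder. The point is that a single rung works whatever
has been decided below $\beta$.

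\begin{lemma}\label{rung}
Let $I,J\subseteq\lambda$ be nonempty, let $R\colon C(K_I)\to C(K_J)$ be positive with
$\|R\|\leq1$, and let $\beta<\lambda$ and $n\in\N$. There are a nonempty finite partial function
$s$ from $\lambda\setminus\beta$ into $\N$ and a family $\W\subseteq P_J$ with $|\W|\leq\cc$ such
that
\begin{enumerate}[(a)]
\item $R1_{[s]_I}\leq2/n$ on $[q]_J$ for every $q\in\W$,
\item every $r\in P_J$ with $\dom r\subseteq\beta$ is compatible with $q\rest\beta$ for some
$q\in\W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P'=\{r\in P_J:\dom r\subseteq\beta\}$. Then $|P'|\leq\mu^\omega=\mu$. For
$\gamma\in\lambda\setminus\beta$ and $k\in\{1,\dots,n\}$ let $f_{\gamma,k}$ be the image under $R$
of the characteristic function of $[\{(\gamma,k)\}]_I$. For a fixed $\gamma$ these $n$ clopen sets
are pairwise disjoint, so
\[f_{\gamma,1}+\dots+f_{\gamma,n}\leq1.\]
Put
\[D_\gamma=\{(q\rest\beta,k):q\in P_J,\ 1\leq k\leq n,\ f_{\gamma,k}\leq2/n\text{ on }[q]_J\}.\]

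Every $r\in P'$ is extended by the first coordinate of some pair in $D_\gamma$. Indeed, at a given
point of $[r]_J$ some $f_{\gamma,k}$ is at most $1/n$. So $f_{\gamma,k}<2/n$ on some
$[q']_J\subseteq[r]_J$, and we can take $q=q'\cup r$.

Let $A_\gamma\subseteq D_\gamma$ be maximal among the sets in which distinct pairs have
incompatible first coordinates. By the previous paragraph and maximality, every $r\in P'$ is
compatible with the first coordinate of some pair in $A_\gamma$. By Lemma \ref{PI},
$A_\gamma$ is a subset of $P'\times\{1,\dots,n\}$ with at most $\cc$ elements. There are at most
$\mu^\cc=\mu<\lambda$ such subsets. Hence there are distinct
$\gamma_1,\dots,\gamma_n\in\lambda\setminus\beta$ for which all the sets $A_{\gamma_k}$ are equal to
one set $A$.

Define $s(\gamma_k)=k$ for $1\leq k\leq n$. Each pair $(r,k)\in A$ belongs to $D_{\gamma_k}$, so we
can choose $q\in P_J$ with $q\rest\beta=r$ and $f_{\gamma_k,k}\leq2/n$ on $[q]_J$. Let $\W$ consist
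of the chosen functions $q$. Then (b) holds, and (a) holds because
$R1_{[s]_I}\leq f_{\gamma_k,k}$ for every $k$.
\end{proof}

\begin{lemma}\label{ladder}
Let $I$, $J$ and $R$ be as in Lemma \ref{rung}, and let $a\in P_I$ and $i\in I$. There are
$\alpha\in S_{i,a}$ and $b\in P_I$ extending $a$ such that
\[\inf_{x\in[p]_J}(R1_{[b]_I})(x)=0\]
for every $p\in P_J$ which does not accumulate at $\alpha$.
\end{lemma}
\begin{proof}
For all $\beta<\lambda$ and $n\in\N$ fix $s(\beta,n)$ and $\W(\beta,n)$ as in Lemma \ref{rung}. As
$\lambda$ is regular and greater than $\cc$, there is $h(\beta)\in(\beta,\lambda)$ which contains
the domains of all the functions $s(\beta,n)$ and of all the members of the families
$\W(\beta,n)$, for $n\in\N$. The ordinals closed under $h$ form a closed unbounded subset of
$\lambda$, so one of them, say $\alpha$, lies in $S_{i,a}$.

Since $\alpha$ has cofinality $\omega$, there is an increasing sequence $(\beta_n)_{n\in\N}$ with
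supremum $\alpha$ such that $\sup\dom a<\beta_1$ and $h(\beta_n)\leq\beta_{n+1}$. Put
\[b=a\cup\bigcup_{n\in\N}s(\beta_n,n).\]
The domain of $s(\beta_n,n)$ is a finite subset of $[\beta_n,\beta_{n+1})$. So $b$ is a function
which accumulates only at $\alpha$ and where $a$ does. As $\alpha\in S_{i,a}$ and $b$ extends $a$,
we have $b\in P_I$.

Suppose that $p\in P_J$ does not accumulate at $\alpha$. For all large $n$ the domain of $p$ is
disjoint from $[\beta_n,\alpha)$. For such an $n$ use Lemma \ref{rung} (b) to choose
$q\in\W(\beta_n,n)$ such that $q\rest\beta_n$ is compatible with $p\rest\beta_n$. Since
$\dom q\subseteq\alpha$, the functions $p$ and $q$ are compatible. On the nonempty set
$[p]_J\cap[q]_J$ we have
\[0\leq R1_{[b]_I}\leq R1_{[s(\beta_n,n)]_I}\leq2/n.\]
As $n$ can be arbitrarily large, the infimum is zero.
\end{proof}

\begin{theorem}\label{large}
For every nonempty $I\subseteq\lambda$ the space $K_I$ is confining and $C(K_I)$ has density
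$\lambda$. If $I,J\subseteq\lambda$ are nonempty and $I\not\subseteq J$, then no operator from
$C(K_I)$ into $C(K_J)$ is one-to-one. In particular, among the spaces $C(K_I)$ there are $2^\lambda$
with no one-to-one operator from any of them into another.
\end{theorem}
\begin{proof}
The clopen sets $[\{(\gamma,1)\}]_I$ for $\gamma<\lambda$ are distinct, because
$\{(\gamma,1),(\gamma',2)\}\in P_I$ for $\gamma\neq\gamma'$. So the density is at least $\lambda$. By
Lemmas \ref{system} (3) and \ref{PI} (4) it is at most $\lambda^\cc=\lambda$.

To verify the hypothesis of Lemma \ref{test}, fix $R$ and $a\in P_I$, and apply Lemma \ref{ladder}
with $J=I$ and any $i\in I$. The sets $S_{i,a}$ are pairwise disjoint, so every $p\in P_I$ which
accumulates at $\alpha$ extends $a$. Therefore the conclusion of Lemma \ref{ladder} applies to every
$p\in P_I$ incompatible with $a$. So $K_I$ is confining.

Now let $i\in I\setminus J$ and let $T\colon C(K_I)\to C(K_J)$ be an operator. Write $T=R_1-R_2$ as in
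Lemma \ref{regular}. We may assume that $R=R_1+R_2$ has norm at most one. Apply Lemma \ref{ladder}
with this $i$ and $a=\emptyset$. No member of $P_J$ accumulates at $\alpha$, so $R1_{[b]_I}$ has
infimum zero on every $[p]_J$. By Lemma \ref{system} (1) and continuity, $R1_{[b]_I}=0$. Hence
$T1_{[b]_I}=0$.

Finally, $\lambda$ has $2^\lambda$ subsets none of which contains another: identify $\lambda$ with
$\lambda\times\{0,1\}$ and take the graphs of all functions from $\lambda$ into $\{0,1\}$.
\end{proof}

\section{The construction in density continuum}

Put $k_n=(n!)^2$. By recursion on $n\in\N$ define
\begin{itemize}
\item $m_n=|\Omega_1\times\dots\times\Omega_{n-1}|$, with $m_1=1$,
\item $F_n=\{1,\dots,nk_nm_n\}$,
\item $\Omega_n$, the family of all subsets of $F_n$ with at most $k_n$ elements.
\end{itemize}
Let $\Omega=\prod_{n\in\N}\Omega_n$. A cylinder of height $h\geq0$ is the set of all points of
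$\Omega$ with prescribed first $h$ coordinates. In this section a ladder is a function $u$, defined
on an infinite subset of $\N$, such that $u(n)\in F_n$ for all $n\in\dom u$. It determines the set
\[Z_u=\{z\in\Omega:u(n)\in z(n)\text{ for all }n\in\dom u\}.\]
By a representation of a set $p\subseteq\Omega$ we mean an equality
\[p=C\cap Z_{u_1}\cap\dots\cap Z_{u_r},\]
where $C$ is a cylinder, $r\geq0$, and $u_1,\dots,u_r$ are ladders.

\begin{lemma}\label{amalgamation}
Let $p_1,\dots,p_t\subseteq\Omega$ be given with representations, and let $n\in\N$. Suppose that
\begin{enumerate}[(i)]
\item all the cylinders in these representations have height less than $n$,
\item some $\sigma\in\Omega_1\times\dots\times\Omega_{n-1}$ is an initial segment of a point of each
$p_i$,
\item each $j\geq n$ lies in the domains of at most $k_j$ of the ladders in these representations.
\end{enumerate}
Then $p_1\cap\dots\cap p_t\neq\emptyset$.
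\end{lemma}
\begin{proof}
For $j<n$ let $z(j)=\sigma(j)$. For $j\geq n$ let $z(j)$ be the set of all values $u(j)$, where $u$
ranges over those ladders in the representations which are defined at $j$. By (iii), $z\in\Omega$. By
(i) and (ii), $z$ belongs to all the cylinders and meets the requirements of all the ladders below
$n$. The other requirements hold by the definition of $z$.
\end{proof}

Fix a family $\A$ of $\cc$ infinite subsets of $\N$ with pairwise finite intersections, and split it
into subfamilies $\A_0,\A_1,\dots$ of cardinality $\cc$. We define systems
$P_0\subseteq P_1\subseteq\dots$ on $\Omega$, each of cardinality at most $\cc$, and we label each of
their members $a$ by a set $A_a\in\A$.
\begin{itemize}
\item $P_0$ is the family of all cylinders.
\item Given $P_m$, label those of its members which have no label yet by distinct members of $\A_m$.
\item $P_{m+1}$ consists of all nonempty finite intersections of sets which either belong to $P_m$ or
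have the form $a\cap Z_u$, where $a\in P_m$ and $u$ is a ladder whose domain is a cofinite subset of
$A_a$.
\end{itemize}
Let $P=\bigcup_mP_m$. This is a system of cardinality at most $\cc$, and its distinct members have
distinct labels.

\begin{lemma}\label{representation}
Every $p\in P$ has a representation in which, for each of the ladders $u$, there is $a\in P$ with
$p\subseteq a$ and $\dom u\subseteq A_a$.
\end{lemma}
\begin{proof}
Use induction on $m$ for $p\in P_m$. The property passes from $a$ to the sets $a\cap Z_u$ used in the
definition of $P_{m+1}$. It also passes to nonempty finite intersections, since a nonempty
intersection of finitely many cylinders is a cylinder.
\end{proof}

From now on each $p\in P$ is considered with one fixed representation of this kind.

\begin{lemma}\label{ccc}
The space $K_P$ is c.c.c. and $C(K_P)$ has density $\cc$.
\end{lemma}
\begin{proof}
Consider an uncountable subfamily of $P$. For some $l$, uncountably many of its members are
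represented with a cylinder of height at most $l$ and with at most $l$ ladders. Take $n>l$ with
$k_n\geq2l$. Two of these members contain points with the same first $n-1$ coordinates, so they meet
by Lemma \ref{amalgamation}. By Lemma \ref{system}, $K_P$ is c.c.c.

There are arbitrarily large finite families of disjoint cylinders, so $K_P$ is infinite. An infinite
complete Boolean algebra has at least $\cc$ elements, and Lemma \ref{system} (3) gives the upper bound
$\cc^\omega=\cc$.
\end{proof}

\begin{theorem}\label{small}
There is a confining c.c.c. space $K$ such that $C(K)$ has density $\cc$.
\end{theorem}
\begin{proof}
We take $K=K_P$. By Lemma \ref{ccc} it remains to verify the hypothesis of Lemma \ref{test}. Fix a
positive operator $R$ on $C(K)$ with $\|R\|\leq1$, and fix $a\in P$.

Choose $n_0$ greater than the height of the cylinder in the representation of $a$, and such that
$k_{n_0}$ is greater than the number of ladders in it. Put
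\[D=\{n\in A_a:n\geq n_0\},\qquad Y=\prod_{n\in D}F_n.\]
Each $u\in Y$ is a ladder, and $Z_u$ puts no restriction on the coordinates below $n_0$. So
$b_u=a\cap Z_u$ is nonempty by Lemma \ref{amalgamation}, and hence $b_u\in P$. We will show that one
of the sets $b_u$ is as required.

Suppose not. Then for every $u\in Y$ there is $p_u\in P$, disjoint from $a$, such that $R1_{[b_u]}$
has a positive infimum on $[p_u]$. Let $v$ be a ladder in the representation of $p_u$. By Lemma
\ref{representation}, $\dom v\subseteq A_{a'}$ for some $a'\in P$ containing $p_u$. Since $p_u$ is
nonempty and disjoint from $a$, we have $a'\neq a$, and so $\dom v\cap D$ is finite. It follows that
$Y=\bigcup_{l\in\N}Y_l$, where $Y_l$ is the set of those $u\in Y$ for which
\begin{enumerate}
\item the representation of $p_u$ has a cylinder of height at most $l$ and at most $l$ ladders,
\item none of these ladders is defined at any $n\in D$ with $n>l$,
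\item $R1_{[b_u]}>1/l$ on $[p_u]$.
\end{enumerate}

By the Baire category theorem in the compact space $Y$, some $Y_l$ is dense in a nonempty basic open
set. This open set restricts only finitely many coordinates. So there is $n\in D$ with $n>l$ such that
for every $i\in F_n$ we can choose $u_i\in Y_l$ with $u_i(n)=i$. Pick a point $z_i\in p_{u_i}$ for each
$i\in F_n$. There are $m_n$ possibilities for the first $n-1$ coordinates of $z_i$, and
$|F_n|=nk_nm_n$. Hence there is $H\subseteq F_n$ with $|H|=nk_n$ such that these coordinates are the
same for all $i\in H$.

We apply Lemma \ref{amalgamation} to the sets $p_{u_i}$ for $i\in H$. Condition (i) follows from (1),
and (ii) follows from the choice of $H$. For $j=n$, condition (iii) follows from (2). For $j>n$ it
holds because the total number of ladders is at most
\[l|H|\leq n^2k_n\leq k_{n+1}\leq k_j.\]
So the sets $p_{u_i}$ for $i\in H$ have a common point, and by Lemma \ref{system} (2) there is
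$x\in\bigcap_{i\in H}[p_{u_i}]$. Put $f=\sum_{i\in H}1_{[b_{u_i}]}$. By (3),
\[(Rf)(x)>\frac{|H|}{l}=\frac{nk_n}{l}>k_n.\]

On the other hand, if $z\in b_{u_i}$, then $i=u_i(n)\in z(n)$, and $z(n)$ has at most $k_n$ elements.
So any $k_n+1$ of the sets $b_{u_i}$ have empty intersection. By Lemma \ref{system} (2) the same is true
of the sets $[b_{u_i}]$, which means that $\|f\|\leq k_n$. This contradicts $\|R\|\leq1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} C. D. Aliprantis, O. Burkinshaw, \emph{Positive Operators}, Springer, Dordrecht, 2006.

\bibitem{accgm} A. Avil\'es, F. Cabello S\'anchez, J. M. F. Castillo, M. Gonz\'alez, Y. Moreno,
\emph{Separably Injective Banach Spaces}, Lecture Notes in Math. 2132, Springer, 2016.

\bibitem{bj} T. Bartoszy\'nski, H. Judah, \emph{Set Theory: On the Structure of the Real Line},
A K Peters, Wellesley, 1995.

\bibitem{bp} C. Bessaga, A. Pe\l czy\'nski, \emph{Banach spaces non-isomorphic to their Cartesian
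squares. I}, Bull. Acad. Polon. Sci. 8 (1960), 77--80.

\bibitem{figiel} T. Figiel, \emph{An example of infinite dimensional reflexive Banach space
non-isomorphic to its Cartesian square}, Studia Math. 42 (1972), 295--306.

\bibitem{gs} M. Goldstern, S. Shelah, \emph{Many simple cardinal invariants}, Arch. Math. Logic 32
(1993), 203--221.

\bibitem{gm} W. T. Gowers, B. Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math.
Soc. 6 (1993), 851--874.

\bibitem{haydon} R. Haydon, \emph{On dual $L^1$-spaces and injective bidual Banach spaces}, Israel J.
Math. 31 (1978), 142--152.

\bibitem{jech} T. Jech, \emph{Set Theory}, third millennium edition, Springer, Berlin, 2003.

\bibitem{kelley} J. L. Kelley, \emph{Banach spaces with the extension property}, Trans. Amer. Math.
Soc. 72 (1952), 323--326.

\bibitem{koppelberg} S. Koppelberg, \emph{Handbook of Boolean Algebras}, Vol. 1, North-Holland,
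Amsterdam, 1989.

\bibitem{kkm} M. Korpalski, P. Koszmider, W. Marciszewski, \emph{Counting spaces of functions on
separable compact lines}, arXiv:2602.09143.

\bibitem{few} P. Koszmider, \emph{Banach spaces of continuous functions with few operators}, Math. Ann.
330 (2004), 151--183.

\bibitem{kss} P. Koszmider, S. Shelah, M. \'Swi\k{e}tek, \emph{There is no bound on sizes of
indecomposable Banach spaces}, Adv. Math. 323 (2018), 745--783.

\bibitem{kucharski} K. Kucharski, \emph{Function spaces on separable compact lines}, arXiv:2607.02713.

\bibitem{kunen} K. Kunen, \emph{Set Theory. An Introduction to Independence Proofs}, North-Holland,
Amsterdam, 1980.

\bibitem{lindenstrauss} J. Lindenstrauss, \emph{On complemented subspaces of $m$}, Israel J. Math. 5
(1967), 153--156.

\bibitem{rosenthal-acta} H. P. Rosenthal, \emph{On injective Banach spaces and the spaces
$L^\infty(\mu)$ for finite measures $\mu$}, Acta Math. 124 (1970), 205--248.

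\bibitem{rosenthal-studia} H. P. Rosenthal, \emph{On relatively disjoint families of measures, with some
applications to Banach space theory}, Studia Math. 37 (1970), 13--36.

\bibitem{semadeni} Z. Semadeni, \emph{Banach spaces non-isomorphic to their Cartesian squares. II},
Bull. Acad. Polon. Sci. 8 (1960), 81--84.

\bibitem{shelah} S. Shelah, \emph{Constructions of many complicated uncountable structures and Boolean
algebras}, Israel J. Math. 45 (1983), 100--146.

\bibitem{voigt} J. Voigt, \emph{The projection onto the center of operators in a Banach lattice},
Math. Z. 199 (1988), 115--117.

\end{thebibliography}

\end{document}
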